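\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pred}{Proposition}[section]

\newcommand{\dvo}{\noindent{\it Proof. }}
\newcommand{\edvo}{\ \rule{6pt}{6pt}\par\medskip}
\newcommand{\pt}[2]{\par\medskip{\bf #1.} {\it #2.}\ }

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\FF}{{\mathbb{F}}}

\numberwithin{equation}{section}

\title{Uniqueness and non-uniqueness of generic coverings of the plane with
A-D-E-singularities.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a generic covering $f:X\to\PP^2$ by a surface with
A-D-E-singularities is determined by its discriminant curve $B$, when it is not
known which nodes and cusps of $B$ come from singular points of $X$. We prove
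that if $\deg f\ge 40$, then $f$ and the double plane are the only generic
coverings branched along $B$. For $m$-canonical coverings, $m\ge1$, degree
$12$ suffices. The bound cannot be lowered to Chisini's value $5$: the
discriminant curve of the six-sheeted covering by an abelian surface of type
$(1,3)$ also carries four generic triple planes. The value $5$ is correct if
one prescribes the cusps of $B$ over which $X$ is non-singular.
\end{abstract}

\section*{Introduction}

Let $X$ be an irreducible complex projective surface with at most
A-D-E-singularities, and let $f:X\to\PP^2$ be a finite morphism of degree
$N\ge2$ with branch (discriminant) curve $B$ of degree $d$. Following
V.S.~Kulikov and Vik.S.~Kulikov \cite[2.1]{KK}, we call $f$ a {\it generic
covering} if, over a neighbourhood of each point $b\in B$, it consists of
unramified sheets and exactly one of the following:

(i) a double plane $z^2=h(x,y)$, where $h=0$ is a reduced equation of $B$; this
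is a {\it fold} if $B$ is non-singular at $b$, and otherwise $b$ is called an
{\it s-point};

(ii) two folds $z_1^2=x$ and $z_2^2=y$; then $b$ is a {\it p-node};

(iii) a {\it pleat} $y=z^3+xz$; then $b$ is a {\it p-cusp}.

\noindent Two coverings are {\it equivalent} if they are isomorphic over $\PP^2$.

Chisini's conjecture \cite{Ch} says that, among non-singular surfaces, a
generic covering of degree at least $5$ is determined by $B$. In degrees $3$
and $4$ this fails \cite{Ca}. Vik.S.~Kulikov \cite{K1} proved uniqueness when
the degree exceeds a function of the invariants of $B$. Nemirovski \cite{N}
deduced from this and the Bogomolov--Miyaoka--Yau inequality that degree $12$
is enough, and generic linear projections were treated in \cite{K3}. The
constant $12$ has been carried over to a version of the conjecture for normal
surfaces \cite{K2}, to other singularities of $B$ \cite{MP,K4}, and to higher
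dimensions \cite{K5}. As far as we know, the results with an absolute constant
all compare coverings with the same local behaviour over $B$. In the survey
\cite{K4} this is part of the definition of a Chisini theorem.

For singular surfaces the curve $B$ does not determine the local behaviour. Let
$f_1,f_2$ be generic coverings of degrees $N_1,N_2$ with the same curve $B$. A
node may be an s-point for $f_1$ and a p-node for $f_2$. We write $n_{sp}$ for
the number of such nodes, and define $n_{ps},n_{pp}$ and, for cusps,
$c_{sp},c_{ps},c_{pp}$ in the same way. Let $n_i$ and $c_i$ be the numbers of
p-nodes and p-cusps of $f_i$, and put
\begin{equation}\tag{1}\label{rho}
\begin{gathered}
a_i=d^2-2n_i-2c_i,\\
\rho=a_1-2n_{sp}-2c_{sp}-c_{pp}=a_2-2n_{ps}-2c_{ps}-c_{pp}.
\end{gathered}
\end{equation}
In this notation the main inequality of \cite{KK} (Theorem 0.2 there) says that
nonequivalent coverings satisfy
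\begin{equation}\tag{2}\label{old}
N_2\le 2a_1/\rho .
\end{equation}
The right side depends on the curve and on both coverings.

Our first result is an absolute bound, with no hypothesis on the singular
points. Degree two has to be left out, since the double plane branched along
$B$ is always a generic covering.

\begin{thm}\label{T1}
Let $f_1,f_2$ be nonequivalent generic coverings of degrees $N_1,N_2\ge3$ with
the same discriminant curve. Then
$$N_1\le39\quad\mbox{and}\quad N_2\le 39 .$$
Moreover, $N_1\le11$ if $n_{ps}=0$, and $N_1\le9$ if $N_2\le4$.
\end{thm}

One would like to replace $39$ by $4$, as in Chisini's conjecture. Our second
result shows that this is impossible, even if the surface of larger degree is
non-singular.

\begin{thm}\label{T2}
For almost every abelian surface $X$ with a polarization $L$ of type $(1,3)$,
the system $|L|$ defines a generic covering of degree $6$. Its discriminant
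curve, which has degree $18$, $72$ cusps and $36$ nodes, is also the
discriminant curve of four pairwise nonequivalent generic coverings of degree
$3$. Each of these four surfaces has singularities $36A_1+18A_2$.
\end{thm}

Thus the least degree from which on a generic covering is unique, apart from
the double plane, lies between $7$ and $40$. We do not determine it, and we do
not know whether there are nonequivalent coverings with the same curve and both
degrees at least $5$.

Thirdly, we show that every such example is caused by cusps of type sp or ps;
nodes alone cannot cause it. A generic covering of degree $4$ has a {\it cubic
resolvent}, obtained by composing its monodromy with $S_4\to S_3$. The
resolvent is a generic covering with the same curve $B$ and the same p-cusps.

\begin{thm}\label{T3}
Two generic coverings with the same discriminant curve and the same set of
p-cusps become equivalent after each covering of degree $4$ is replaced by its
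cubic resolvent. In particular, they are equivalent if one of them has degree
at least $5$.
\end{thm}

No condition is put on the nodes here. For non-singular surfaces the condition
on the cusps is automatic, so the classical form of Chisini's conjecture is a
special case.

Finally, let $S$ be the minimal resolution of $X$, and $L$ the class on $S$ of
the preimage of a line. The covering is {\it $m$-canonical} if $L\equiv mK_S$.
Theorem 0.3 of \cite{KK}, stated for $m\ge5$ and extended to most cases with
smaller $m$ at the end of that paper, compares two $m$-canonical coverings with
equal $K_S^2$ and $\chi({\cal O}_S)$. We allow the second covering to be arbitrary.

\begin{thm}\label{T4}
Let $f$ be a generic covering of degree at least $12$ such that $K_S$ is nef
and $K_S\cdot L\le L^2$. Then every generic covering of degree at least $3$
with the same discriminant curve is equivalent to $f$. This applies to all
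$m$-canonical coverings with $m^2K_S^2\ge12$, and so to all those with $m\ge4$.
\end{thm}

The proof of Theorem \ref{T1} follows the plan of \cite{K1,KK,N}: the Hodge
index theorem is played against Miyaoka's inequality. We apply the index
theorem on the common Galois closure instead of the fibre product. There each
suitable representation of the Galois group gives an inequality. One of these
sharpens (\ref{old}). Another bounds the number of pleats from below, and this
is what controls $n_{sp}$ and $n_{ps}$.

The Galois closure is described in \S 1, and Miyaoka's inequality is put into
the required form in \S 2. In \S 3 we prove the main inequalities and Theorem
\ref{T1}. Theorems \ref{T2}, \ref{T3} and \ref{T4} are proved in \S 4, \S 5 and
\S 6.

\section{Local structure of the Galois closure.}

\pt{1.1}{The group of a pair of coverings}
Let $f_1,f_2$ be generic coverings with discriminant curve $B$. The group
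$\pi_1(\PP^2\setminus B)$ is generated by meridians of $B$. The monodromy of
$f_i$ is transitive and sends meridians to transpositions, so its image is
$S_{N_i}$. Let $G\subset S_{N_1}\times S_{N_2}$ be the image of the product of
the two monodromies, and let $T\subset G$ be the set of images of all
meridians. It generates $G$ and is invariant under conjugation. An element of
$T$ is a pair $t=(t_1,t_2)$ of transpositions, and every transposition in
$S_{N_i}$ occurs as $t_i$. We identify a transposition with the two-element set
which it moves.

\begin{lem}\label{equiv}
If the two projections $G\to S_{N_i}$ have the same kernel, then $f_1$ and
$f_2$ are equivalent.
\end{lem}

\dvo The monodromies then differ by an isomorphism $S_{N_1}\to S_{N_2}$ which
preserves transpositions. Such an isomorphism is induced by a bijection of the
sheets. A normal covering is determined by its monodromy. \edvo

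\pt{1.2}{Stabilizers}
Let $q:Y\to\PP^2$ be the irreducible normal Galois covering with group $G$.
Call a node or cusp of $B$ {\it essential} if it is a p-node or p-cusp for at
least one of $f_1,f_2$. The stabilizer $G_y$ of a point $y$ over $b\in B$ is
the image of the local fundamental group at $b$. There are three cases.

1) The point $b$ is not essential. All local meridians have the same image, so
$G_y\simeq\ZZ_2$ and $Y$ is locally the double plane $z^2=h(x,y)$.

2) The point $b$ is an essential node. Then $G_y\simeq\ZZ_2^2$ is generated by
two distinct commuting elements of $T$, and $q$ is locally
$(z_1,z_2)\mapsto(z_1^2,z_2^2)$.

3) The point $b$ is an essential cusp. Then $G_y$ is generated by two distinct
elements of $T$ satisfying the braid relation. Hence $G_y\simeq S_3$, and $q$
is locally the quotient of $\CC^2$ by the reflection group $S_3$ (the Vi\`ete
map of \cite[2.4.2]{KK}).

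Elements of $T$ are odd in both factors, so $T\cap G_y$ has $1$, $2$ and $3$
elements respectively. For distinct $t,t'\in T\cap G_y$ we have
\begin{equation}\label{table}
|t_i\cap t_i'|=\begin{cases}
2&\mbox{if $b$ is an s-point of $f_i$,}\\
1&\mbox{if $b$ is a p-cusp of $f_i$,}\\
0&\mbox{if $b$ is a p-node of $f_i$.}
\end{cases}
\end{equation}

The surface $Y$ has only A-D-E-singularities, so curves on it have rational
intersection numbers and the Hodge index theorem holds. Let $D_t$ be the fixed
curve of $t\in T$. Then $q^*B=2\sum_{t\in T}D_t$. Two different curves $D_t$
meet only over essential points, where $Y$ is non-singular, and they meet
transversally.

\section{Numerical invariants of a generic covering.}

\pt{2.1}{Chern numbers}
Let $f:X\to\PP^2$ be a generic covering of degree $N$ with $n_p$ p-nodes and
$c_p$ p-cusps. Let $n_s$ and $c_s$ be the numbers of singular points of $X$ of
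types $A_1$ and $A_2$. Put $a=d^2-2n_p-2c_p$. Formulae (4.11), (4.12$'$) and
(4.14) of \cite{KK} give, for the minimal resolution $S$,
\begin{equation}\label{chern}
K_S^2=9N-6d+\tfrac12a,\qquad e(S)=3N-3d+a-c_p .
\end{equation}

\pt{2.2}{A bound for the singularities}
Miyaoka's theorem \cite{Mi} says that if $K_S$ is nef, then
$$\sum_{x\in{\rm Sing}\,X}\Bigl(\mu_x+1-\frac1{\nu_x}\Bigr)\le e(S)-\frac13K_S^2 ,$$
where $\mu_x$ is the Milnor number and $\nu_x$ is the order of the local
fundamental group. A base change will remove the condition on $K_S$.

\begin{lem}\label{miy}
Every generic covering satisfies
$$6c_p+9n_s+16c_s\le 5a-2d .$$
If $K_S$ is nef, the right side can be replaced by $5a-6d$.
\end{lem}

\dvo Points of types $A_1$ and $A_2$ contribute $3/2$ and $8/3$ to Miyaoka's
sum, and the other terms are positive. With (\ref{chern}) this gives the second
assertion.

In general $K_S+2L$ is nef. Indeed, by the cone theorem it is enough to test it
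on extremal rational curves $E$ with $K_S\cdot E<0$. Such a curve is not a
$(-2)$-curve, so $L\cdot E\ge1$. Either $K_S\cdot E\ge-2$, or $E$ is a line on
$S=\PP^2$, and in the latter case $L\cdot E\ge2$ because $N\ge2$.

Choose a coordinate triangle in general position with respect to $B$, and let
$f':X'\to\PP^2$ be the base change of $f$ by $\phi=(x_0^3:x_1^3:x_2^3)$. A
common subcovering of $\phi$ and of the Galois closure of $f$ has no branch
curve, so it is trivial. Hence $X'$ is irreducible. The local models show that
$f'$ is generic, with $d'=3d$, and with $a,c_p,n_s,c_s$ multiplied by $9$. The
class $K_{X'}$ is the pull-back of $K_X+2L$, so it is nef. The second assertion
for $f'$ is the first one for $f$. \edvo

\section{Proof of the main inequalities.}

In this section $f_1,f_2$ are nonequivalent generic coverings with the same
curve $B$, and $N_1,N_2\ge3$.

\pt{3.1}{The index theorem with coefficients in a representation}
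Let $G$ act orthogonally on a Euclidean space $E$ with no nonzero invariant
vectors. Let $\varphi:T\to E$ be an equivariant map whose values are unit
vectors. For an essential point $b$ put
$\gamma_b=\langle\varphi(t),\varphi(t')\rangle$, where $t\ne t'$ are elements
of $T$ fixing a point over $b$. All such unordered pairs are conjugate, so
$\gamma_b$ is well defined. Put $w_b=2$ for a node and $w_b=4$ for a cusp.

\begin{lem}\label{hodge}
We have $d^2\le\sum_b w_b(1-\gamma_b)$, the sum being over essential points.
\end{lem}

\dvo Let $H$ be the preimage on $Y$ of a line. The vector
$\sum_t(D_t\cdot H)\varphi(t)$ is invariant, hence zero. So for each
orthonormal coordinate $\varphi_k$ of $\varphi$, the real divisor
$\sum_t\varphi_k(t)D_t$ is orthogonal to $H$ and has non-positive square.
Summing over $k$ gives
$$\sum_{t,t'}\langle\varphi(t),\varphi(t')\rangle\,D_t\cdot D_{t'}\le0 .$$
Subtract this from $\sum_{t,t'}D_t\cdot D_{t'}=|G|d^2/4$. The terms with $t=t'$
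cancel, and
$$\frac{|G|d^2}4\le\sum_{t\ne t'}
\bigl(1-\langle\varphi(t),\varphi(t')\rangle\bigr)D_t\cdot D_{t'} .$$
Over an essential node there are $|G|/4$ points, each counted for two ordered
pairs $(t,t')$. Over an essential cusp there are $|G|/6$ points, each counted
for six. \edvo

\pt{3.2}{Three representations}
We apply the lemma to two representations of $S_{N_i}$ and to a tensor product.

\begin{pred}\label{main}
For $i=1,2$ we have
\begin{gather}
N_ia_i\le2d^2,\label{V}\\
2d^2+(N_i-1)(N_i-4)a_i\le2(N_i-1)(N_i-2)c_i,\label{W}\\
\rho\le\frac{2a_1}{N_2}+\frac{2a_2}{N_1}-\frac{4d^2}{N_1N_2}.\label{VV}
\end{gather}
\end{pred}

\dvo 1) Let $V_i\subset\RR^{N_i}$ be the space of vectors with sum of
coordinates zero. Let $\varphi_i(t)$ be the projection to $V_i$ of the
indicator vector of $t_i$, scaled to length one. Before scaling, the scalar
products are $|t_i\cap t_i'|-4/N_i$. By (\ref{table}),
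$$1-\gamma_b=k_i\,\epsilon_i(b),\qquad k_i=\frac{N_i}{N_i-2},$$
where $\epsilon_i(b)$ is $0$, $\frac12$, $1$ at an s-point, a p-cusp, a p-node
of $f_i$ respectively. Since $\sum w_b\epsilon_i(b)=2n_i+2c_i=d^2-a_i$, Lemma
\ref{hodge} gives $d^2\le k_i(d^2-a_i)$. This is (\ref{V}).

2) Write $N=N_i$. If $N=3$, then $n_i=0$ and (\ref{W}) is an equality. Let
$N\ge4$. In the space of real functions on two-element subsets of
$\{1,\dots,N\}$, let $W$ be the subspace of functions $v$ with
$\sum_{s\ni j}v(s)=0$ for all $j$. It has no nonzero invariants. The vectors of
$W$ fixed by the stabilizer of a subset $s$ form a line, spanned by the
function $v_s$ with
$$v_s(s')=1,\quad-\frac1{N-2},\quad\frac2{(N-2)(N-3)}
\qquad\mbox{for }|s\cap s'|=2,\ 1,\ 0 .$$
The projection to $W$ of the delta function at $s$ is a positive multiple of
$v_s$. Hence the cosine of the angle between $v_s$ and $v_{s'}$ is $v_s(s')$.
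Lemma \ref{hodge} for $\varphi(t)=v_{t_i}/|v_{t_i}|$ gives
$$d^2\le2n_i\,\frac{(N-1)(N-4)}{(N-2)(N-3)}+4c_i\,\frac{N-1}{N-2}.$$
Substituting $2n_i=d^2-a_i-2c_i$, we get (\ref{W}).

3) The $G$-modules $V_1,V_2$ are irreducible, and by Lemma \ref{equiv} their
kernels differ. So $V_1\otimes V_2$ has no nonzero invariants. For
$\varphi=\varphi_1\otimes\varphi_2$ we have
$1-\gamma_b=k_1\epsilon_1+k_2\epsilon_2-k_1k_2\epsilon_1\epsilon_2$. By
(\ref{rho}),
$$\sum w_b\,\epsilon_1(b)\epsilon_2(b)=2n_{pp}+c_{pp}=\rho+d^2-a_1-a_2 .$$
Therefore
$$d^2\le k_1(d^2-a_1)+k_2(d^2-a_2)-k_1k_2(\rho+d^2-a_1-a_2).$$
Dividing by $k_1k_2$ and using $1/k_i=1-2/N_i$, we get (\ref{VV}). \edvo

\pt{3.3}{Consequences}
Inequalities (\ref{V}) and (\ref{VV}) contain the inequality (\ref{old}) of
\cite{KK} and its mirror image
\begin{equation}\label{KKi}
N_1\rho\le2a_2 .
\end{equation}
Let $c=c_{pp}+c_{ps}+c_{sp}$ be the number of essential cusps, so that
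$c_i\le c$. From (\ref{V}) and (\ref{W}),
\begin{equation}\label{ac}
a_i\le2c\,\frac{N_i-1}{N_i-2}.
\end{equation}
We also have
\begin{equation}\label{small}
d^2\le6c\qquad\mbox{if }N_2\le4 .
\end{equation}
For $N_2=4$ this follows from (\ref{W}), and for $N_2=3$ from (\ref{ac}) and
$d^2=a_2+2c_2$.

Lemma \ref{miy} for $f_1$ gives
\begin{equation}\label{M1}
6c+10c_{sp}+9n_{sp}\le5a_1-\lambda d,
\end{equation}
where $\lambda=2$ in general and $\lambda=6$ if the canonical class of the
first surface is nef. Multiply by $2$ and substitute
$2n_{sp}=a_1-\rho-c_{pp}-2c_{sp}$. We get
$3c_{pp}+12c_{ps}+14c_{sp}+2\lambda d\le a_1+9\rho$, and hence
\begin{equation}\label{M2}
3c+2\lambda d\le a_1+9\rho .
\end{equation}

\pt{3.4}{Proof of Theorem \ref{T1}}
Suppose that $N_1\ge40$. By (\ref{ac}), $a_1\le\frac{39}{19}c$, and then
(\ref{M2}) gives $c<\frac{19}2\rho$. In particular $\rho>0$. By (\ref{KKi}),
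$$a_2\ge20\rho>2c .$$
Put $u=N_2-1$. Now (\ref{ac}) for $i=2$ gives
\begin{equation}\label{low}
c\ge10\rho\,\frac{u-1}u .
\end{equation}
Comparing this with $c<\frac{19}2\rho$, we see that $u\le19$. By (\ref{V}) and
(\ref{M2}),
\begin{equation}\label{dlow}
2d^2\ge40a_1>120(c-3\rho).
\end{equation}

If $u=2$, then (\ref{small}) and (\ref{dlow}) give $c<\frac{10}3\rho$, which
contradicts (\ref{low}). Let $3\le u\le19$. Since $a_2>2c$, inequality
(\ref{W}) gives
$$2d^2\le2u(u-1)c-u(u-3)a_2\le4uc .$$
By (\ref{dlow}), $(30-u)c<90\rho$. By (\ref{low}) it follows that
$(30-u)(u-1)<9u$, that is, $u^2-22u+30>0$. But this convex function equals
$-27$ at both $u=3$ and $u=19$. The contradiction proves $N_1\le39$, and
$N_2\le39$ follows by symmetry.

If $n_{ps}=0$, then $a_2-\rho=c_{pp}+2c_{ps}$. Lemma \ref{miy} for $f_2$ gives
$0\le6(a_2-\rho)<5a_2$. So $0<a_2<6\rho$, and $N_1<12$ by (\ref{KKi}).

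If $N_2\le4$, then (\ref{small}), (\ref{M1}) and (\ref{V}) give
$d^2\le6c<5a_1\le10d^2/N_1$, so $N_1\le9$. \edvo

\section{Coverings of degrees six and three with the same discriminant curve.}

Lange and Sernesi \cite{LS} showed that the branch curve of a general abelian
surface of type $(1,3)$ has $72$ cusps and $36$ nodes or tacnodes, a tacnode
being counted twice; see also \cite{CS}. We have to exclude tacnodes and to
locate the cusps, and we do both directly in 4.1--4.3. The triple planes are
constructed in 4.4.

\pt{4.1}{The covering and its symmetries}
For $\tau$ in the Siegel upper half-space of degree $2$ let
$X=X_\tau=\CC^2/(\tau\ZZ^2+(\ZZ\oplus3\ZZ))$. The functions
$$\theta_j(z)=\sum_{n\in\ZZ^2+(0,j/3)}
\exp(\pi i\,{}^tn\tau n+2\pi i\,{}^tnz),\qquad j=0,1,2,$$
form a basis of sections of a line bundle $L$ of type $(1,3)$. If $(X,L)$ is
not a polarized product of elliptic curves, then $|L|$ has no base points
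\cite[\S 10.1]{BL}. It then defines a finite morphism $f:X\to\PP^2$ of degree
$6$.

Translations by $(0,1)$ and $\tau(0,1/3)$ generate a group $K\simeq\ZZ_3^2$.
Together with $\iota:z\mapsto-z$ they generate a group $\Gamma$ of order $18$.
The map $f$ is equivariant, the three generators acting on $\PP^2$ by
${\rm diag}(1,\omega,\omega^2)$ with $\omega=e^{2\pi i/3}$, by a cyclic
permutation of the coordinates, and by $x_1\leftrightarrow x_2$. This action is
faithful and does not depend on $\tau$. The group $\Gamma$ has nine
involutions, all conjugate to $\iota$, and eight elements of order $3$, each
with only isolated fixed points on $\PP^2$.

The three matrices generate the group $G(3,3,3)$ of order $54$. It is generated
by reflections of order two, and its ring of invariants is freely generated by
$$p_1=x_0^3+x_1^3+x_2^3,\qquad p_2=x_0x_1x_2,\qquad
w=x_0^3x_1^3+x_1^3x_2^3+x_2^3x_0^3 .$$
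Thus $\PP^2/\Gamma$ is the quadratic cone $\PP(1,1,2)$.

\begin{lem}\label{smooth}
If $X$ has Picard number one, then the ramification divisor $R$ of $f$ is a
non-singular connected curve of genus $28$.
\end{lem}

\dvo The divisor $R$ is given by the section
$J=\det(\theta_j,\partial_1\theta_j,\partial_2\theta_j)$ of $L^3$. The lifts to
$L$ of the two translations commute up to a cube root of unity. So $K$ acts on
$L^3$, and $L^3$ descends to a bundle $M$ on $X/K$ with $M^2=6$ and $h^0(M)=3$.
The sections $p_1(\theta),p_2(\theta),J$ are $K$-invariant. The first two are
even and independent, and $J$ is odd. So they form a basis of $H^0(M)$, and the
trace of $\iota$ on this space is $1$.

By the holomorphic Lefschetz formula this trace is $\frac14\sum\pm1$, the signs
being those by which $\iota$ acts on the fibres of $M$ at the $16$ fixed points.
So ten signs are positive. At these ten points the curve $R'=R/K$ has odd
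multiplicity, and hence has an $\iota$-invariant branch. The curve $R'$ is
reduced and irreducible, because $M$ generates the N\'eron--Severi group of
$X/K$. Its normalization carries an involution with at least ten fixed points,
so its genus is at least $4$. Since the arithmetic genus of $R'$ is $4$, both
$R'$ and $R$ are non-singular. Finally, $R$ is ample and $R^2=54$. \edvo

The curve $R'$ is the hyperelliptic curve of genus $4$ studied in \cite{BS}.
The lemma applies to almost all $\tau$. From now on $\tau$ ranges over the open
set $\cal S$ on which $f$ is a morphism and $R$ is non-singular.

\pt{4.2}{Infinitesimal deformations}
At a point where $df=0$ the Jacobian would vanish to order two. So $df$ has
rank one along $R$, and ${\cal N}=f^*T_{\PP^2}/T_X$ is a line bundle on $R$.
The Euler sequence gives $\chi({\cal N})=3\chi(L)=9$, whence
$\deg{\cal N}=36$.

Differentiating $f$ with respect to $\tau$ gives a linear map
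$T_\tau{\cal S}\to H^0({\cal N})$. Its composition with the coboundary map to
$H^1(T_X)$ is, up to sign, the Kodaira--Spencer map of the family $X_\tau$,
which is injective. So the image $U\subset H^0({\cal N})$ has dimension $3$. It
consists of $\Gamma$-invariant sections.

Let $\pi:R\to R/\Gamma$ be the quotient map; it has degree $18$. Ratios of
sections in $U$ are invariant. Hence the moving part of $|U|$ is the pull-back
of a two-dimensional linear system of degree at most $36/18=2$. This forces
\begin{equation}\label{U}
R/\Gamma\simeq\PP^1,\qquad{\cal N}\simeq\pi^*{\cal O}(2),\qquad
U=\pi^*H^0(\PP^1,{\cal O}(2)).
\end{equation}

\pt{4.3}{The covering is generic}
A singularity which persists when $\tau$ varies imposes linear conditions on
$U$. We compare these conditions with (\ref{U}).

\begin{lem}\label{gen}
For almost all $\tau$ the covering $f$ is generic, and the cusps of $B$ have
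trivial stabilizers in $\Gamma$.
\end{lem}

\dvo Consider tuples $(\tau,b,r_1,\dots,r_k)$, where the $r_i$ are distinct
points of $R$ over $b$. The {\it type} of a tuple records the stabilizer
$\Gamma_b$, the local degrees $\mu_i$ of $f$ at $r_i$, and which of the lines
$\ell_i=df(T_{r_i}X)$ in $T_b=T_b\PP^2$ coincide. There are finitely many
types. The tuples of one type form a locally closed analytic set, hence a
countable union of complex manifolds. By Sard's theorem, for almost all $\tau$
every tuple over $\tau$ extends to a holomorphic family of tuples of the same
type over a neighbourhood of $\tau$. Fix such a $\tau$ and a point $b\in B$,
and let $r_1,\dots,r_k$ be all the points of $R$ over $b$.

In suitable affine coordinates near $b$, and coordinates $x,z$ centred at
$r_i(\tau)$, we have
$$f_\tau=b(\tau)+(x,g(x,z,\tau)),$$
where $g(0,z,\tau)$ vanishes at $z=0$ to order $\mu_i$. The curve $R$ is
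$\partial g/\partial z=0$, so the scheme-theoretic fibre of $R$ over $b$ is the
divisor $R_b=\sum(\mu_i-1)r_i$. A derivative $\dot g$ with respect to $\tau$
lies in the ideal $(x,z^{\mu_i})$, so it vanishes on $R_b$. Thus on $R_b$ the
corresponding section of $U$ is the image of the vector $\dot b\in T_b$. The
section is invariant, so by averaging we may take this vector in
$T_b^{\Gamma_b}$.

Let $\delta$ be the least divisor on $\PP^1$ with $\pi^*\delta\ge R_b$. By
(\ref{U}), the restriction of $U$ to $R_b$ has dimension $\min(3,\deg\delta)$.
Therefore
\begin{equation}\label{rank}
1\le\deg\delta\le{\rm rank}\bigl(T_b^{\Gamma_b}\to H^0({\cal N}|_{R_b})\bigr)\le2 .
\end{equation}
In particular $T_b^{\Gamma_b}\ne0$, so $\Gamma_b$ has no element of order $3$.

1) Let $\Gamma_b$ be trivial. Then $\pi$ is unramified at the points $r_i$ and
separates them, so $\deg R_b=\deg\delta\le2$. If $R_b=r_1$, we have a fold. If
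$R_b=2r_1$, we have a point of local degree $3$ with non-singular ramification
divisor, which is a pleat \cite[Corollary 1.1]{KK}. If $R_b=r_1+r_2$, we have
two folds. By (\ref{rank}) the map $T_b\to T_b/\ell_1\oplus T_b/\ell_2$ has
rank two, so $\ell_1\ne\ell_2$ and $b$ is a p-node.

2) Let $\Gamma_b$ have order two; we may assume that it is generated by
$\iota$. Choose coordinates at $b$ with $\iota(x,y)=(x,-y)$. By (\ref{rank}),
$\deg\delta=1$. So $R_b$ is $r$ or $2r$ with $\iota r=r$, or else
$R_b=r+\iota r$ with $\iota r\ne r$. The first case is a fold.

In the second case $r$ is a pleat. Take a parameter $z$ on $R$ at $r$ with
$\iota^*z=-z$. Then $f|_R=z^2v+O(z^3)$, where $v$ spans $\ell_1$, and
equivariance gives $\iota v=v$. But $\iota$ acts by $-1$ on $T_rX$, and hence on
$\ell_1$. So this case does not occur.

In the third case we have two folds interchanged by $\iota$. By (\ref{rank}),
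$\partial/\partial x\notin\ell_1$, so the branches of $B$ are $x=\phi(y)$ and
$x=\phi(-y)$. Suppose that they are tangent. Since the type persists,
$\partial_y\phi(0,\tau)=0$ for all nearby $\tau$. Near $r$ the sections in $U$
have the form $\dot\phi(y)\,\partial/\partial x$, and so all of them satisfy
$\dot\phi'(0)=0$. This contradicts (\ref{U}), because $\pi$ is unramified at
$r$. Hence $b$ is a p-node. \edvo

For such $\tau$ the curve $B$ is irreducible of degree $R\cdot L=18$. Since
$K_X^2=e(X)=0$, formulae (\ref{chern}) give $a=108$, $c_p=72$ and $n_p=36$.

\pt{4.4}{Proof of Theorem \ref{T2}}
Let $F=0$ be the equation of $B$. A reflection in $G(3,3,3)$ cannot change the
sign of $F$, since $B$ does not contain its mirror. So $F$ is invariant, and
$$F=b_0w^3+b_2w^2+b_4w+b_6,$$
where $b_k$ is a form of degree $k$ in $p_1,p_2$. This equation defines the
irreducible curve $B/\Gamma$ on the cone $\PP(1,1,2)$. By Lemma \ref{gen} the
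quotient map is a local isomorphism at the cusps of $B$. Hence $B/\Gamma$ has
$72/18=4$ ordinary cusps away from the vertex. They lie on different rulings,
since a nonzero polynomial of degree at most $3$ in $w$ cannot have two double
roots.

Choose three of these cusps, and let $h$ be a cubic form in $p_1,p_2$ vanishing
on their rulings. After subtracting a quadratic form in $p_1,p_2$ from $w$, we
may assume that $w=0$ at the three cusps. They are singular points, so $h^2$
divides $b_6$ and $h$ divides $b_4$. As $F$ is irreducible, $b_6\ne0$.
Rescaling $h$, we write $b_6=h^2$ and $b_4=2hl$ with $l$ linear. Then
$$F=b_0w^3+(b_2-l^2)w^2+Q^2,\qquad Q=h+lw .$$
At each of the three points, $w$ and $Q$ give local coordinates. The point is
not a node, so $b_2-l^2$ vanishes there. A binary quadratic form with three
zeros is zero. Thus $b_0\ne0$, again by irreducibility, and on $\PP^2$ we obtain
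$$F=P^3+Q^2,\qquad P=b_0^{1/3}w,\quad\deg P=6,\quad\deg Q=9 .$$
The curves $P=0$ and $Q=0$ meet transversally, and exactly in the $54$ cusps of
$B$ which lie over the three chosen points.

Consider the surface
$$z^3+3Pz+2Q=0$$
in the total space of ${\cal O}_{\PP^2}(3)$. It is a triple covering of $\PP^2$
with discriminant $-108F$. Over each of the $54$ points it is a pleat. Over any
other point of $B$ the cubic has one simple and one double root. So the
covering splits locally into an unramified sheet and a double plane branched
along $B$. Every component of the surface passes through the pleats, which are
non-singular points, so the surface is irreducible.

We have obtained a generic covering with singular points over the $36$ nodes
and the remaining $18$ cusps. The four choices of three cusps of $B/\Gamma$
give four different sets of p-cusps, hence four nonequivalent coverings. \edvo

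\section{Coverings with the same p-cusps.}

We return to the notation of \S 1.

\pt{5.1}{Double coverings of the fibre square}
Consider
$$Z=Y\times_{\PP^2}Y=\bigcup_{g\in G}Y_g,\qquad Y_g=\{(gy,y):y\in Y\}.$$
Let $Y^0$ be the non-singular part of $Y$, and $Z^0=Z\cap(Y^0\times Y^0)$. We
let $G$ act on $Z$ through the first factor.

We use the following Lefschetz theorem of Goresky and MacPherson
\cite[Part II, 1.1]{GM}, \cite[Theorem 9.1]{FL}. {\it Let $V$ be a connected
non-singular variety of dimension $n$, let $p:V\to\PP^r$ be a morphism with
finite fibres, and let $\Lambda_\varepsilon$ be the $\varepsilon$-neighbourhood
of a linear subspace of codimension $k$. For small $\varepsilon$ we have
$\pi_i(V,p^{-1}(\Lambda_\varepsilon))=0$ for $i\le n-k$.} The passage from the
diagonal to a linear subspace in the next proof is due to Deligne; see
\cite{FL}.

\begin{lem}\label{lef}
If a class $\xi\in H^1(Z,\FF_2)$ vanishes on every $Y_g$, then its restriction
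to $Z^0$ is $G$-invariant.
\end{lem}

\dvo Put $\hat Y=Y\times_{\PP^2}(\CC^3\setminus0)$ and
$V=(\hat Y\times\hat Y)/\CC^*$. Let $\hat Y^0$ and $V^0$ be the parts over
$Y^0$ and $Y^0\times Y^0$. The natural map $p:V\to\PP^5$ is finite over the
open set of points $(v:v')$ with $v,v'\in\CC^3\setminus0$. This open set
contains the plane $\Lambda=\{v=v'\}$, and $p^{-1}(\Lambda)=Z$.

The class $\xi$ extends to a neighbourhood of $Z$, and by properness this
neighbourhood contains $p^{-1}(\Lambda_\varepsilon)$ for small $\varepsilon$.
By the Lefschetz theorem with $n=5$ and $k=3$, the inclusion of
$V^0\cap p^{-1}(\Lambda_\varepsilon)$ in $V^0$ is an isomorphism on $\pi_0$ and
$\pi_1$. So $\xi|_{Z^0}$ extends to $V^0$.

By the K\"unneth formula, the pull-back of the extension to
$\hat Y^0\times\hat Y^0$ is $\alpha\times1+1\times\beta$ with
$\alpha,\beta\in H^1(\hat Y^0,\FF_2)$. Restricting to the graph of $g$ gives
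$g^*\alpha+\beta=0$ for every $g$. Hence $\alpha$ is invariant. So $\xi|_{Z^0}$
becomes invariant after pull-back to a $\CC^*$-bundle over $Z^0$. This
pull-back is injective on $H^1$. \edvo

\pt{5.2}{From local relations to global ones}
For $t,t'\in T$ put $\sigma_i(t,t')=|t_i\cap t_i'|\bmod2$. If $f_1$ and $f_2$
have the same p-cusps, then (\ref{table}) shows that $\sigma_1=\sigma_2$ for
every pair with a common fixed point on $Y$.

\begin{lem}\label{parity}
If $f_1,f_2$ have the same p-cusps and $N_1\ge3$, then
$\sigma_1(t,t')=\sigma_2(t,t')$ for all $t,t'\in T$.
\end{lem}

\dvo Let $e(s)$ be the indicator vector modulo $2$ of a transposition $s$. The
transposition acts on vectors by $v\mapsto v+(v\cdot e(s))e(s)$. Let $G$ act on
$M=\FF_2^{N_1}$ through the first factor. Fix a sheet $j$ of $f_2$, and let
$\eta(t)$ be the $j$-th coordinate of $e(t_2)$. Put
$\psi(t)=\eta(t)e(t_1)\in M$. Extend $\psi$ to words in $T$ by the rule
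$\psi(\omega\omega')=\psi(\omega)+\omega\psi(\omega')$.

Clearly $\psi(tt)=0$. Let $t''=tt't\in T$. We have
$$te(t_1')=e(t_1''),\qquad tt'e(t_1)=e(t_1)+\sigma_1e(t_1''),\qquad
\eta(t'')=\eta(t')+\sigma_2\eta(t).$$
Therefore the word $\omega=t\,t'\,t\,t''$, which equals $1$ in $G$, satisfies
\begin{equation}\label{word}
\psi(\omega)=\bigl(\eta(t')+\sigma_1\eta(t)+\eta(t'')\bigr)e(t_1'')
=\eta(t)(\sigma_1+\sigma_2)\,e(t_1'').
\end{equation}
Each group $G_y$ is presented by the generators $T\cap G_y$ and the relators
$tt$ and $tt'tt''$. By (\ref{word}), $\psi$ vanishes on these relators. So it
defines a map $\psi_y:G_y\to M$ with $\psi_y(hh')=\psi_y(h)+h\psi_y(h')$. If
$G_y\subset G_{y_0}$, then $\psi_y$ is the restriction of $\psi_{y_0}$.

As a topological space, $Z$ is the quotient of $G\times Y$ by
$(g,y)\sim(gh,y)$, $h\in G_y$. For a linear form $l$ on $M$, let $\tilde Z$ be
the quotient of $G\times Y\times\FF_2$ by
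$$(g,y,\epsilon)\sim\bigl(gh,\,y,\,\epsilon+l(g\psi_y(h))\bigr),\qquad h\in G_y .$$
This is an unramified double covering of $Z$. Indeed, near the class of
$(g_0,y_0)$ it is trivialized by the function
$(g_0k,y,\epsilon)\mapsto\epsilon+l(g_0\psi_{y_0}(k))$, $k\in G_{y_0}$, which
is constant on equivalence classes. The covering is trivial over each $Y_g$, so
Lemma \ref{lef} applies to its class.

Let $g_0=1,g_1,g_2,g_3,g_4=1$ be the partial products of the word $\omega$.
Choose $y_i\in Y^0$ fixed by its $i$-th letter, and put $y_0=y_4$. Join
$(g_{i-1},y_{i-1})$ to $(g_{i-1},y_i)\sim(g_i,y_i)$ by a path in
$\{g_{i-1}\}\times Y^0$. The four paths form a loop in $Z^0$. The monodromy of
$\tilde Z$ along this loop is $l(\psi(\omega))$, and along its translate by $g$
it is $l(g\psi(\omega))$. By Lemma \ref{lef} these are equal. Since $l$ is
arbitrary, $\psi(\omega)$ is $G$-invariant.

The vector $e(t_1'')$ is not invariant, because $N_1\ge3$. Choosing $j\in t_2$,
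we obtain $\sigma_1=\sigma_2$ from (\ref{word}). \edvo

\pt{5.3}{Proof of Theorem \ref{T3}}
After passing to resolvents we may assume $N_1,N_2\ne4$. If $N_1=N_2=2$, the
monodromies coincide. Otherwise we may assume $N_1\ge3$ and apply Lemma
\ref{parity}. Some pair has $\sigma_1=1$, so $N_2\ge3$ as well.

For $N\ge3$, $N\ne4$, a transposition $s\in S_N$ is determined by the parities
of $|s\cap s'|$ for all transpositions $s'$. Indeed, if $\tilde s$ gives the
same parities, then $e(s)+e(\tilde s)$ is a constant vector. Its weight is $0$,
$2$ or $4$, so it is zero. Hence, for $t\in T$, each of $t_1,t_2$ determines the
other.

Let $(1,g_2)\in G$. Conjugation by this element preserves $T$ and fixes each
$t_1$, so it fixes each $t_2$. Thus $g_2$ commutes with all transpositions, and
$g_2=1$. The same argument applies to $(g_1,1)$. Both projections of $G$ are
injective, and Lemma \ref{equiv} completes the proof. \edvo

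\section{Uniqueness of pluricanonical coverings.}

\pt{6.1}{The invariants}
Let $f_1=f$ satisfy the hypotheses of Theorem \ref{T4}. Suppose that $f_2$ is a
nonequivalent generic covering of degree $N_2\ge3$ with the same curve. Since
$d=(K_S+3L)\cdot L$ and $N_1=L^2$, the number $x=d/N_1$ lies in $[3,4]$. By
(\ref{V}), $a_1\le2xd\le8d$. Now (\ref{M1}) and (\ref{M2}) with $\lambda=6$ give
\begin{equation}\label{can}
c\le\Bigl(\frac{5x}3-1\Bigr)d,\qquad9\rho\ge3c+4d .
\end{equation}
As $N_1\ge12$, inequality (\ref{KKi}) gives $a_2\ge6\rho\ge2c+\frac83d$.

\pt{6.2}{Proof of Theorem \ref{T4}}
Put $u=\max(N_2-1,3)$. By (\ref{W}) if $N_2\ge4$, and by (\ref{small}) if
$N_2=3$, we have
$$2d^2+\frac83u(u-3)d\le4uc .$$
Here $2d^2=2xN_1d\ge24xd$. Using the bound for $c$ in (\ref{can}), we arrive at
$$2u^2-(5x+3)u+18x\le0 .$$
The discriminant $(5x+3)^2-144x$ is convex in $x$ and equals $-108$ at $x=3$
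and $-47$ at $x=4$. So it is negative on $[3,4]$, and the inequality has no real
solution $u$. This contradiction proves the first assertion.

For an $m$-canonical covering $K_S$ is nef, $K_S\cdot L=L^2/m$ and
$\deg f=m^2K_S^2$. This gives the second assertion. \edvo

\end{document}
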